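\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Cutting and Gluing of Lefschetz Fibrations: A Bound on Minimal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\MinVol}{\mathrm{MinVol}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\subjclass[2020]{Primary 53C23. Secondary 57K20, 57K43.}

\begin{abstract}
We define cuttings of a Lefschetz fibration, a two-parameter analogue of the block and tube models of hyperbolic $3$-manifolds. We use them to prove that a surface bundle or Lefschetz fibration $X$ over a closed surface, with fiber genus $g\geq2$, has a metric with $|\sec|\leq1$ and volume at most $C_g(|\chi(X)|+1)$, whatever its monodromy. For fixed $g$ this determines Gromov's minimal volume of $X$ up to constants. We conjecture a bound which is uniform in $g$.
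\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary of Results}

In \cite{Gro82}, Gromov attached to a closed smooth manifold $X$ its \textit{minimal volume}
\[
\MinVol(X):=\inf\{\vol(X,\mathbf g):|\sec_{\mathbf g}|\leq1\}.
\]
Characteristic numbers bound it from below. An upper bound requires the construction of a metric, and for a fibered manifold the obvious metrics grow with the complexity of the monodromy. Over the circle this growth is unavoidable: mapping tori of a fixed surface of genus at least two have unbounded minimal volume.

This paper settles the corresponding problem in dimension four. Is the minimal volume of a surface bundle or Lefschetz fibration over a surface bounded in terms of the two genera and the number of critical points? The answer is yes, and the bound is linear in the Euler characteristic.

\medskip
\noindent\textbf{Theorem \ref{main}:} If $X$ is a Lefschetz fibration of genus $g\geq2$ over a closed surface, then
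\[
c\,|\chi(X)|\leq\MinVol(X)\leq C_g\,(|\chi(X)|+1),
\]
where $c>0$ is absolute and $C_g$ depends only on $g$.
\medskip

Surface bundles and achiral fibrations are included. The lower bound is the classical consequence of the Chern-Gauss-Bonnet formula, so the content is the upper bound. Its combinatorial source is the following estimate.

\medskip
\noindent\textbf{Theorem \ref{linear}:} Every surface bundle over a compact surface $\Sigma$ with boundary admits a picture in the curve graph of its fiber whose area is linear in $|\chi(\Sigma)|$ and in the length of the prescribed boundary data.
\medskip

We apply this estimate to smaller and smaller subsurfaces of the fiber.

\medskip
\noindent\textbf{Definition \ref{def:cutting}/Theorem \ref{cutting}:} The fibers of $X$ can be cut along curves so that what remains consists of a linear number of standard parts and of bundles of pairs of pants of linear total complexity.
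\medskip

The cuts sweep out circle bundles, and these can be collapsed. The construction also gives a finiteness theorem.

\medskip
\noindent\textbf{Theorem \ref{finite}:} For fixed fiber genus and Euler characteristic, the total spaces of Lefschetz fibrations fall into finitely many diffeomorphism types once certain submanifolds fibered by circles have been removed.
\medskip

We do not estimate $C_g$. The dependence on $g$ that we expect is recorded as Conjecture \ref{conj}.

\subsection{Context and Motivation}

For the manifolds considered here, the known general results on minimal volume are lower bounds. Gromov showed that minimal volume dominates a multiple of the simplicial volume \cite{Gro82}. Hoster and Kotschick \cite{HK01} and Bucher \cite{Buc09} bounded the simplicial volume of a surface bundle from below by multiples of its Euler characteristic, and LeBrun derived lower bounds from Seiberg-Witten theory \cite{LeB01}. The main tool for upper bounds is the collapsing theory of Cheeger and Gromov \cite{CG86}, but a manifold with $\chi\neq0$ cannot collapse everywhere with bounded curvature. We know of no earlier upper bound for the minimal volume of these fibrations which is independent of the monodromy.

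The class is a large one: by Donaldson's theorem \cite{Don99}, it contains a blow-up of every closed symplectic $4$-manifold. For holomorphic fibrations, the theorem of Parshin and Arakelov leaves only finitely many non-isotrivial families with given fiber genus, base curve and critical values. In the smooth category, Bowditch proved that there are finitely many \textit{atoroidal} surface bundles with given fiber and base \cite{Bow09}; see also Dahmani and Fujiwara \cite{DF09}. Without such a hypothesis finiteness fails (Section \ref{sec:infinite}). Theorems \ref{main} and \ref{finite} describe what survives of it.

Several ideas in the proof are borrowed. The division into blocks and tubes is modeled on Minsky's construction in dimension three \cite{Min10}, and the induction over subsurfaces on the hierarchies of Masur and Minsky \cite{MM00}. Shortening by Dehn twists in the presence of acylindricity underlies the finiteness theorems just mentioned. The principle that isoperimetric inequalities for discs and annuli give a bound linear in the genus is due to Postle and Thomas \cite{PT18}, who used it for graph coloring. The filling of short loops by tightening follows Webb \cite{Web15,Web20}, who proved a linear isoperimetric inequality for curve complexes.

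The feature special to a two-dimensional base is the following. A long sequence of changes in one part of the fiber takes place across a family of parallel closed curves in the base, and these curves can be made short. Changes in disjoint parts of the fiber may cross each other in the base arbitrarily often. Such crossings cost nothing, because we give the base a different metric for each part of the fiber and interpolate between these metrics inside the collapsed tubes.

\subsection{Organization of the Paper}

Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:pictures} proves the estimate for pictures. Section \ref{sec:cutting} gives the cutting algorithm, and Section \ref{sec:metric} builds the metric. Section \ref{sec:examples} contains examples, including some which show that the theorem fails over bases of every other positive dimension. Section \ref{sec:apps} draws consequences. Appendix \ref{sec:loops} proves a lemma on short loops in the curve graph.

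\section{Preliminaries}\label{sec:prelim}

\subsection{Lefschetz Fibrations}

By a \textit{Lefschetz fibration} we mean a smooth map $X\to B$ from a closed connected oriented $4$-manifold onto a closed oriented surface of genus $h$, with $n\geq0$ critical points lying in distinct fibers. Each critical point has the form $(z,w)\mapsto zw$ in a chart of either orientation. The regular fiber $F$ is connected of genus $g\geq2$. For fixed $g$ there are finitely many models for the preimage of a small disc around a critical value. We have $\chi(X)=4(g-1)(h-1)+n$, and we set
\[
N:=h+n+1.
\]
Constants implicit in $O(\cdot)$ depend only on $g$.

\subsection{Curves and Domains}

A \textit{curve} in a compact surface is an isotopy class of essential, non-peripheral simple closed curves. A \textit{domain} $W$ is a component of the surface obtained by cutting $F$ along a multicurve, possibly empty. Domains are taken up to isotopy in $F$, and two domains are \textit{disjoint} if their interiors are. If $W$ has genus $\gamma$ and $\beta$ boundary circles, its \textit{complexity} is $\xi(W):=3\gamma-3+\beta$. A proper subdomain has smaller complexity. The group $\Mod(W):=\pi_0\mathrm{Diff}^+(W)$ may permute and rotate the boundary circles.

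If $\xi(W)\geq2$, the curve graph $\cC(W)$ joins distinct disjoint curves. If $\xi(W)=1$, it joins distinct curves of least possible intersection and is the Farey graph. We write $d$ for its metric and use the following facts.

\begin{itemize}
\item[(C1)] $\cC(W)$ is connected, and its geodesic triangles are $\delta$-slim for some integer $\delta\geq1$ \cite{MM99}.
\item[(C2)] For each $r$ there are $D_0$ and $J$ such that, if $d(x,y)\geq D_0$, at most $J$ elements of $\Mod(W)$ move both $x$ and $y$ by at most $r$ \cite{Bow08}. For the Farey graph this follows from \cite[Proposition 5.2]{Osi16}.
\item[(C3)] A multicurve has subsurface projections of diameter at most $3$ \cite{MM00}. The intersection number of two curves is bounded in terms of the largest distance between their projections, taken over $W$ and over all subsurfaces, annuli included, to which both project \cite{CR07,Wat17}.
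\item[(C4)] $\Mod(W)$ acts properly and cocompactly on the locally finite marking graph \cite{MM00}. For each $q$ there is $\kappa$ such that every nonempty set $S$ of at most $q$ markings has a \textit{barycenter} $\beta(S)$ with two properties. The markings $\beta(\phi S)$ and $\phi\beta(S)$ are within distance $\kappa$ for all $\phi\in\Mod(W)$. The base curves of $\beta(S)$ lie within $\kappa$, in $\cC(W)$, of a geodesic between base curves of members of $S$. This is \cite[Theorem E]{DMS23} with the remark following it; for orbits of periodic elements see also \cite{Tao13}.
\end{itemize}

We also use the connectivity of pants graphs \cite{HT80}, Fenchel-Nielsen coordinates, and the fact that a periodic mapping class has a nonempty connected fixed set in Teichm\"uller space \cite{FM12}.

\subsection{Separators}

\begin{lemma}\label{separator}
There is an absolute constant $c_0$ with the following property. Let a graph with $A$ vertices embed in an orientable surface of genus at most $e$, and let $r\geq1$. Then one can delete at most $c_0(\sqrt{eA}+A/\sqrt r)$ vertices so that each remaining component has at most $r$ vertices.
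\end{lemma}

\begin{proof}
Deleting $O(\sqrt{eA})$ vertices makes the graph planar \cite{DV95}. The planar case is in \cite{LT80}.
\end{proof}

\section{Pictures in the Curve Graph}\label{sec:pictures}

In this section $W$ is a fixed domain with $\xi(W)\geq1$, and constants depend only on its topological type.

\subsection{Words and Pictures}

The curves in the fibers of an oriented $W$-bundle form a covering space of the base. A \textit{label} on a subset of the base is a continuous section of this covering.

A \textit{word} consists of a $W$-bundle over a circle, a finite set of \textit{breaks} on the circle, and a label on their complement. The labels on the two sides of a break must be adjacent in $\cC(W)$. The \textit{length} is the number of breaks. Thus a word of length $\ell\geq0$ with monodromy $\phi$ is described by a path $v_0,\dots,v_\ell$ in $\cC(W)$ with $v_\ell=\phi(v_0)$. We take words up to isomorphism, allowing reversal of the circle.

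\begin{definition}
Let $\cL$ be a set of words, and fix a $W$-bundle over a compact oriented surface $\Sigma$. An \textit{$\cL$-picture} consists of the following data.
\begin{itemize}
\item \textbf{Cells}: finitely many disjoint discs and annuli in the interior of $\Sigma$. The monodromy around an annular cell must have finite order.
\item \textbf{Edges}: finitely many disjoint arcs, properly embedded in the complement of the interiors of the cells. Each has at least one end on a cell.
\item \textbf{Labels}: a label on the rest of $\Sigma$, taking adjacent values on the two sides of each edge.
\end{itemize}
The word on each boundary circle of each cell must belong to $\cL$. The \textit{area} of the picture is its number of cells.
\end{definition}

Pictures with matching boundary data can be glued. In particular, to extend given words on $\partial\Sigma$, we may \textit{split} along an arc: choose a properly embedded arc, place on it a path in $\cC(W)$ joining the labels at its ends, and extend over the surface cut along the arc.

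\begin{lemma}\label{short}
For each $k$ there are a finite set $\cL$ and a number $A_k$ such that every word of length at most $k$ on the boundary of a disc extends to an $\cL$-picture of area at most $A_k$.
\end{lemma}

We prove this in Appendix \ref{sec:loops}. The next lemma supplies the boundaries of annular cells.

\begin{lemma}\label{periodic}
There is a finite set $\cL'$ of words with the following property. If $\phi\in\Mod(W)$ has finite order and $d(v,\phi v)\leq\ell$, then some path from a curve $w$ to $\phi w$ defines a word of $\cL'$ with monodromy $\phi$, and $d(v,w)=O(\ell+1)$.
\end{lemma}

\begin{proof}
The order of $\phi$ is bounded. Extend $v$ to a marking, let $\beta$ be the barycenter of its orbit under $\phi$, and let $w$ be a base curve of $\beta$. The orbit of $v$ has diameter $O(\ell)$, so (C4) gives $d(v,w)=O(\ell+1)$. It also shows that $\phi$ moves $\beta$ a bounded distance. Hence there are finitely many triples $(\beta,w,\phi)$ up to the action of $\Mod(W)$. Choose one path from $w$ to $\phi w$ for each.
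\end{proof}

From now on $\cL(W)$ is the union of $\cL'$ and the set given by Lemma \ref{short} for $k=16\delta+2$, and a \textit{picture} is an $\cL(W)$-picture. Each cell meets at most $L$ ends of edges, for a constant $L$.

\subsection{Discs and Annuli}

\begin{lemma}\label{iso}
There is a constant $K$ such that boundary words of total length $\ell$ extend to a picture of area at most $K\ell$ when $\Sigma$ is a disc, and at most $K(\ell+1)$ when $\Sigma$ is an annulus.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a disc. If $\ell=0$, no cells are needed. A closed path of length $\ell>16\delta+2$ has a non-geodesic subpath of length at most $8\delta+1$, since local geodesics do not close up \cite[III.H.1.14]{BH99}. Splitting along a geodesic with the same ends leaves one word of length at most $16\delta+2$ and one of length less than $\ell$. Lemma \ref{short} and induction give the bound.

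Let $\Sigma$ be an annulus with monodromy $\phi$. Trivialize the bundle along an arc joining the two boundary circles, and let $v,v'$ be the labels at its ends. Then $\phi$ moves each of them by at most $\ell$. Splitting along the arc gives a picture of area $O(\ell+D)$, where $D:=d(v,v')$.

If $\phi$ has finite order, put an annular cell in the middle of $\Sigma$. Give its boundary circles the words obtained from Lemma \ref{periodic} for $v$ and for $v'$. Each of the two remaining annuli then has boundary length and distance $D$ of size $O(\ell+1)$.

If $\phi$ has infinite order, choose the arc to minimize $D$. Twisting the arc replaces $v'$ by its images under powers of $\phi$, so $d(v,\phi^jv')\geq D$ for all $j\in\Z$. Take $D_0,J$ from (C2) with $r=4\delta$, and let $\sigma$ be a geodesic from $v$ to $v'$. Let $x\in\sigma$ be farther than $J\ell+2\delta$ from both ends, and let $0\leq j\leq J$. Since $\phi^j$ moves the ends of $\sigma$ by at most $J\ell$, slimness of quadrilaterals puts $\phi^jx$ within $2\delta$ of a point $y\in\sigma$. With $a=d(v,x)$ and $b=d(v,y)$, we have
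\[
D\leq d(\phi^jv,v')\leq a+2\delta+D-b,\qquad
D\leq d(v,\phi^jv')\leq b+2\delta+D-a.
\]
Thus $|a-b|\leq2\delta$ and $d(x,\phi^jx)\leq4\delta$. The $J+1$ elements $\phi^j$ are distinct, so any two such points $x$ are less than $D_0$ apart. Therefore $D=O(\ell+1)$.
\end{proof}

\subsection{The Linear Bound}

\begin{theorem}\label{linear}
Let $\Sigma$ be a compact connected oriented surface with nonempty boundary, carrying any $W$-bundle. Boundary words of total length $m$ extend to a picture of area $O(m+|\chi(\Sigma)|+1)$.
\end{theorem}

\begin{proof}
By Lemma \ref{iso} we may assume $e:=-\chi(\Sigma)>0$. Splitting $\Sigma$ into a disc shows that an extension exists. Choose one of least area $A$.

Form the graph whose vertices are the cells and whose edges are the edges with both ends on cells. Slitting each annular cell into a disc shows that this graph embeds in $\Sigma$, whose genus is at most $e$. Fix $r\geq1$. By Lemma \ref{separator}, after discarding
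\[
t\leq c_0L\left(\sqrt{eA}+A/\sqrt r\right)
\]
edges, every component of the graph has at most $r$ cells. Let $\Sigma_1,\Sigma_2,\dots$ be disjoint regular neighborhoods of the corresponding unions of cells and edges. Call their boundary circles \textit{seams}. The words on the seams have total length at most $2t+m$.

The maximal discs bounded by seams are disjoint. For each $\Sigma_i$ not contained in one of them, let $\Sigma_i^+$ be its union with the maximal discs bounded by its own seams. The surfaces $\Sigma_i^+$ are disjoint, and none of their boundary circles is null-homotopic. So at most $e$ of them have negative Euler characteristic, and the others are annuli in at most $3e$ isotopy classes. The annuli in one class all lie in a single annulus bounded by two seams.

Every cell now lies in a maximal disc, in one of these $3e$ or fewer annuli, or in one of at most $e$ surfaces $\Sigma_i$. By minimality, the number of cells in each of these discs and annuli obeys the bound of Lemma \ref{iso}. Each seam bounds at most one of them. Hence
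\[
A\leq K(2t+m)+3Ke+re.
\]
Choose $r$ so that $2Kc_0L/\sqrt r\leq1/2$. Then
\[
A\leq4Kc_0L\sqrt{eA}+2Km+(6K+2r)e,
\]
which gives $A=O(m+e)$.
\end{proof}

\section{Cutting Algorithm}\label{sec:cutting}

\subsection{The Geometric Setup}

Let $\cC$ be the space of pairs $(b,c)$ with $b\in B$ a regular value and $c$ a curve in $F_b$. Let $\cW$ be the space of pairs $(b,W)$ with $W$ a domain in $F_b$. Both are covering spaces of the set of regular values. We complete the sheet $W=F_b$ of $\cW$ to a copy of $B$.

\begin{definition}\label{def:cutting}
A \textit{cutting} is a compact smooth subsurface $R\subset\cC$ such that the set $R_b$ of its curves over each point $b$ is a multicurve, possibly empty. The components of $\partial R$ are its \textit{walls}. Let $R_b^\circ\subset R_b$ consist of the curves in the interior of $R$. A \textit{piece} is a point $(b,W)\in\cW$ such that $W$ is a component of $F_b$ cut along $R^\circ_b$.
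\end{definition}

We always take the walls to project to curves in general position in $B$. Each point $(b,a)$ of a wall lies in one piece, namely the one containing $a$. A \textit{crossing} is a piece containing two wall points. For $b'$ near $b$ we have
\begin{equation}\label{semi}
R_b^\circ\subset R_{b'}^\circ\subset R_{b'}\subset R_b.
\end{equation}

\begin{remark}
If two walls meet in $B$ but their curves lie in different pieces, the meeting is not a crossing. We make no attempt to bound the number of such meetings.
\end{remark}

A \textit{pants word} on a $W$-bundle over a circle is a continuous choice of pants decomposition outside finitely many disjoint intervals, called \textit{gaps}. The decompositions on the two sides of a gap differ by one elementary move, and over the gap only their common curves are retained.

\begin{definition}
A \textit{zone} of $R$ is a compact disc or annulus $D\subset\cW$ such that:
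\begin{itemize}
\item $\partial W\subset R_b^\circ$ for all $(b,W)\in D$;
\item over each circle of $\partial D$, the curves of $R$ inside $W$ form a pants word, and their walls are transverse to $\partial D$;
\item if $D$ is an annulus, it contains no critical value and its monodromy in $\Mod(W)$ has finite order.
\end{itemize}
\end{definition}

Our cuttings come with a finite family of disjoint zones, with boundaries in general position. Distinct points of zones over the same point of $B$ must represent disjoint domains. The family includes \textit{initial zones} $D_0,\dots,D_n\subset B$, which are small discs around one regular value and around the critical values. All pants words of zones will come from a finite list depending only on $g$.

A piece $(b,W)$ \textit{lies in} a subset of $\cW$ if $W\subset W'$ for some point $(b,W')$ of that subset. It is \textit{free} if it does not lie in the interior of a zone. A piece lying in the boundary of a zone has complexity at most one. The \textit{size} of a cutting is its total number of zones, walls and crossings.

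\subsection{Counting Regions}

The pieces which contain no wall point and lie in no zone boundary form an open subset of $\cW$. Call its components \textit{regions}.

\begin{lemma}\label{euler}
If a cutting has size $O(N)$, then $\sum_U(|\chi(U)|+1)=O(N)$, where $U$ runs over its regions.
\end{lemma}

\begin{proof}
The pieces outside the regions form $O(N)$ points, open arcs and circles. The points are the crossings and the ends of the gaps of zones. At most three regions abut each arc or circle, since adding one curve divides a piece into at most two. Every region abuts an arc or circle; otherwise it would project onto the set of regular values, whereas no region meets the fibers over $\partial D_0$. So there are $O(N)$ regions. Each is a connected noncompact surface, and so has $\chi(U)\leq1$.

The Euler characteristics of the pieces over any point of $B$ add up to $\chi(F)$. Integrate this identity over $B$ with respect to compactly supported Euler characteristic. If $W_U$ denotes the type of the domains in $U$, the result is
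\[
\sum_U\chi(W_U)\chi(U)=\chi(F)\chi(B)+O(N)=O(N).
\]
All the weights $\chi(W_U)$ lie between $2-2g$ and $-1$. The terms with $\chi(U)>0$ contribute $O(N)$, and hence so do the others.
\end{proof}

\subsection{Cutting Algorithm}

A \textit{band} is a rectangle in $\cW$ consisting of pieces of complexity one, with two opposite sides on walls and the other two on gaps of zones. The curves on its two walls must be adjacent in the Farey graph.

\begin{theorem}\label{cutting}
Every Lefschetz fibration of genus $g$ has a cutting of size $O(N)$ in which every free piece has complexity at most one, and the free pieces of complexity one form $O(N)$ disjoint bands.
\end{theorem}

\subsection{Proof of the Cutting Theorem}

For each local model of an initial zone, choose a pants decomposition containing the vanishing cycle if there is an essential one. It is invariant under the boundary monodromy. Begin with the cutting which has these curves over thin annuli around the circles $\partial D_i$, with walls at distinct radii. Its size is $O(N)$.

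Suppose that we have a cutting of size $O(N)$ whose free pieces have complexity at most $k\geq1$. Let $\cP\subset\cW$ be the set of free pieces of complexity exactly $k$. By (\ref{semi}), a limit of such pieces is contained in a free piece, and it equals that piece because $k$ is maximal. So $\cP$ is compact.

Near a point $(b,W)\in\cP$ the curves of $\partial W$ persist. Thus $\cP$ is a surface with corners, bounded by the walls in $W$ and, when $k=1$, by gaps of zones. Its corners are crossings or ends of gaps, and the components of its interior are regions. By Lemma \ref{euler},
\begin{equation}\label{count}
\sum_{\Sigma}\big(|\chi(\Sigma)|+\#\{\text{corners of }\Sigma\}+1\big)=O(N),
\end{equation}
where $\Sigma$ runs over the components of $\cP$. Each has nonempty boundary and carries the bundle with fiber $W$ at $(b,W)$.

\subsubsection{The case $k\geq2$}

Adjacent labels are now disjoint curves. A word or picture therefore has a \textit{thickening}, in which each label is extended slightly across the neighboring breaks or edges. Near a break or edge both labels are then present.

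Enlarge each $\Sigma$ to a thin regular neighborhood $\Sigma^+\subset\cW$ with smooth boundary. By compactness we may assume that $\partial W\subset R_b^\circ$ on $\Sigma^+$, and that distinct points of these neighborhoods and of the zones over the same $b$ represent disjoint domains.

Along $\partial\Sigma^+$, the cutting has one curve inside $W$ beside each side of $\Sigma$. Around a corner it passes through $\{a\}$, $\{a,a'\}$, $\{a'\}$. It is thus the thickening of boundary words whose total length is the number of corners. Extend these words to a picture on $\Sigma^+$ by Theorem \ref{linear}. By (\ref{count}), the pictures have $O(N)$ cells in all, and hence $O(N)$ edges. Over $\Sigma^+$, discard the old curves inside $W$, and use the thickening of the picture outside its cells.

To continue into the cells, we fix for each word $v_0,\dots,v_\ell$ of $\cL(W)$ a pants word containing its thickening. At the break between $v_{i-1}$ and $v_i$, choose a pants decomposition containing both. Join successive choices by elementary moves which preserve the intervening label. When $\ell=0$, join a decomposition containing $v_0$ to its image under the monodromy in the same way.

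In a collar of each boundary circle of a cell, insert a fixed model in which, going inward, the thickened word first grows to this pants word and then shrinks to nothing. The part of the cell enclosed by the circles carrying the pants words becomes a new zone.

Over $\Sigma^+$, every free piece inside $W$ is now a proper subdomain. The other pieces have not changed. So all free pieces have complexity at most $k-1$. We have added two arcs of walls for each edge, and boundedly many walls and crossings for each cell. There are no further new crossings, because $\partial W$ separates the new curves from all curves outside $W$. After a small perturbation into general position, the cutting again has size $O(N)$.

We perform this step for $k=3g-3,\dots,2$. The number of steps depends only on $g$.

\subsubsection{The case $k=1$}

There are no crossings in $\cP$, since a domain of complexity one has no pair of distinct disjoint curves. A boundary circle of $\Sigma$ is therefore a wall, or alternates between arcs of walls and gaps. Label the walls by their curves, and put a break in each gap. This defines boundary words in the Farey graph, which we extend to a picture on $\Sigma$ by Theorem \ref{linear}. Again there are $O(N)$ cells and edges.

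Remove from $\Sigma$ the cells and a thin strip around each edge. Where an edge ends in a gap, widen the strip so that it agrees with $\Sigma$ near that gap. Add the labels over the rest of $\Sigma$ to $R$. Each cell now has pants words on its boundary; declare it a zone, and let the curves end just inside it according to a fixed model. The strips are bands, and they contain all free pieces of complexity one. This proves Theorem \ref{cutting}. \qed

\section{Gluing the Metric}\label{sec:metric}

\begin{theorem}\label{main}
For each $g\geq2$ there is a constant $C_g$ such that the total space of every genus $g$ Lefschetz fibration has a Riemannian metric with $|\sec|\leq1$ and volume at most $C_g(|\chi(X)|+1)$. Consequently, for an absolute constant $c>0$,
\[
c\,|\chi(X)|\leq\MinVol(X)\leq C_g\,(|\chi(X)|+1).
\]
\end{theorem}

The lower bound follows from the Chern-Gauss-Bonnet formula. Since $N\leq|\chi(X)|+4g$, it is enough, by rescaling, to find a metric with curvature $O(1)$ and volume $O(N)$.

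\subsection{Two Extension Lemmas}

A metric on a smooth circle bundle is \textit{invariant} if it has the form $\theta^2+\mathbf k$, where $\mathbf k$ is a metric on the base and $\theta$ is a connection form of period one for a reduction of the structure group to $O(2)$. The form $\theta$ is defined up to sign. Reductions, connections and base metrics all extend from closed subsets by partitions of unity.

For every small $\eta>0$, fix an interval $[0,T]$ and a nonincreasing smooth function $f_\eta$ on it which equals $1$ near $0$ and $\eta$ near $T$, and which satisfies
\begin{equation}\label{cusp}
\int_0^Tf_\eta\leq2,\qquad|f_\eta'|+|f_\eta''|\leq c_1f_\eta
\end{equation}
with $c_1$ absolute. A smoothing of $\max(e^{-r},\eta)$ will do. The first lemma is a standard instance of Cheeger-Gromov collapse \cite{CG86}.

\begin{lemma}\label{tube}
Let $Z\to Q$ be a circle bundle over a compact $3$-manifold with nonempty boundary. Let $\theta^2+\mathbf k$ be an invariant metric on $\partial Z$ such that the curvature of $\mathbf k$, $d\theta$ and $\nabla d\theta$ are bounded by $\Lambda$. It extends to a metric on $Z$ which is a product near $\partial Z$, has volume at most $3\vol(\partial Z)$, and has curvature bounded in terms of $\Lambda$ alone.
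\end{lemma}

\begin{proof}
By O'Neill's formulas, the curvature of a metric $\mathbf q+f^2\theta^2$ is bounded in terms of the curvature of the base metric $\mathbf q$ and of
\[
|\nabla^2f|/f,\qquad f|d\theta|,\qquad f|\nabla d\theta|,\qquad|\nabla f|\,|d\theta|.
\]
Extend $\theta$ over $Z$, and extend $\mathbf k$ to a metric $\mathbf k_Q$ on $Q$, both as products near the boundary. Choose $\lambda\geq1$ so that $\lambda^2\mathbf k_Q$ has $|\sec|\leq1$.

Going inward from $\partial Z$, use first a collar with metric $dr^2+\mathbf k+f_\eta(r)^2\theta^2$. By (\ref{cusp}), it has bounded curvature and volume at most $2\vol(\partial Z)$. Next use a collar with metric $dr^2+a(r)^2\mathbf k+\eta^2\theta^2$. Here $a$ increases from $1$ to $\lambda$, is constant near both ends, and satisfies $|a'|+|a''|\leq a$. On the rest of $Z$ use $\lambda^2\mathbf k_Q+\eta^2\theta^2$.

The base metrics of the last two parts do not depend on $\eta$, and their curvature is bounded in terms of $\Lambda$. As $\eta\to0$, the volumes of these parts and their remaining curvature terms tend to zero.
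\end{proof}

\begin{lemma}\label{base}
Let $\Sigma$ be a compact connected oriented surface with $q$ corners. Suppose that a flat metric is given near $\partial\Sigma$, with right angles and with geodesic sides whose lengths lie in a fixed finite set. A boundary circle without corners counts as a side. After restriction to a smaller collar, this metric extends to one with bounded curvature and area $O(q+|\chi(\Sigma)|+1)$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ with bounded valence, three edges on each side, and $O(q+|\chi(\Sigma)|+1)$ triangles. For this, assemble the interior from copies of a fixed triangulated disc and pair of pants with triangular boundaries. As a collar of each boundary circle, use a polygon triangulated in a zigzag, with a small triangle removed from one face and that face subdivided.

Make the triangles equilateral. Smooth the metric at the vertices, and modify it along the boundary to have the required flat collar. Only finitely many local configurations occur, so these changes have bounded curvature and bounded area per triangle. Finally, pull back by a diffeomorphism which matches the collars.
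\end{proof}

\subsection{Hyperbolic Fibers and Tubes}

Take the cutting of Theorem \ref{cutting}. Widen each band slightly in $\cW$, and give it coordinates $(t,s)\in[-2,2]\times[0,1]$ with its walls at $t=\pm1$. We may assume that distinct points of zones and widened bands over the same $b$ represent disjoint domains, except where a band ends on a zone.

Near each boundary circle of a zone, use tangential and normal coordinates $(t,s)$ taken from a fixed model of its pants word. In the model, the cutting is independent of $s$, and the gaps are the middle halves of disjoint intervals of length four. Choose the coordinates so that these intervals are the ends of the widened bands, and so that the two coordinate systems agree there up to translations and signs.

All hyperbolic structures on domains will have geodesic boundary circles of length one. We prescribe them on bands and zones as follows.

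\begin{itemize}
\item \textbf{Bands}: Let $Y$ have complexity one, and let $a,a'$ be adjacent in $\cC(Y)$. The stabilizer $G_Y$ of $\{a,a'\}$ is finite. The subgroup fixing both curves acts trivially on the Teichm\"uller space of $Y$, and the remaining elements act by an involution with a fixed point. So there is a smooth path $y(t)$, $-2\leq t\leq2$, in this Teichm\"uller space which is equivariant when those elements send $t$ to $-t$. Choose it constant for $t\leq-1$, with $a$ of length one. Fix one such path for each of the two types of $Y$, and use it on every widened band, independently of $s$.
\item \textbf{Disc zones}: For each pants word, fix a family of structures on $W$ near $\partial D$ which is independent of $s$, gives length one to the curves of $R$, and restricts to $y(t)$ on the widened gaps. Redefine $R$ inside the zone so that its curves in $W$ end within this collar, in a fixed way. Fix an extension of the family over the disc. In an initial zone we need the family only on the collar, where we fix it as a family of metrics on the local model.
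\item \textbf{Annular zones}: For each boundary word, fix a family over a collar which begins as for a disc zone and ends as a constant family, at a fixed point of the periodic monodromy $\phi$. Over the \textit{middle} of the zone, between its two collars, join the two fixed points by a path in the fixed set of $\phi$. The family there is constant in the circle direction.
\end{itemize}

\begin{lemma}\label{hyp}
Away from smaller discs in the initial zones, the fibers of $X$ have a smooth family of hyperbolic metrics which gives length one to every curve of $R$ and induces the prescribed structures on bands and zones.
\end{lemma}

\begin{proof}
Over a point $b$, the maximal domains belonging to zones or widened bands, together with the remaining pairs of pants, decompose $F_b$. The hyperbolic structure on each part is prescribed. The admissible points of the Teichm\"uller space of $F_b$ therefore form an affine space under twisting along the curves between the parts.

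Admissible smooth sections exist near $b$: extend the prescribed families slightly beyond their bands and zones, keeping them constant in the normal coordinate, and glue with any smooth twists. Two such sections differ by smoothly varying twists. We may thus combine them with a partition of unity. The same argument provides the families along $\partial D$ chosen above.

The space of hyperbolic metrics on $F$ fibers over Teichm\"uller space with contractible fibers \cite{EE69}. So the resulting section lifts to a family of metrics agreeing with those fixed in the initial zones.
\end{proof}

Put $\epsilon=1/10$. Choose a smooth function $\rho:R\to[0,\epsilon^2]$ which is positive in the interior and vanishes transversely on the walls. For curves inside a widened band, take it to be a fixed function of $|t|$, equal to $\epsilon^2$ near $|t|=2$. For curves inside a zone, take it from a fixed model which is independent of $s$ near the boundary. Elsewhere set $\rho=\epsilon^2$. Realize curves as geodesics in the fibers, and define the \textit{tubes}
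\[
Z:=\bigcup_{(b,c)\in R}\{x\in F_b:\mathrm{dist}(x,c)^2\leq\rho(b,c)\}.
\]
By the collar lemma, $Z$ is a compact submanifold with smooth boundary. In Fermi coordinates $(u,\theta)$ it is given by $u^2\leq\rho$. The equidistant circles make it a circle bundle over a compact $3$-manifold.

The complement $M:=X\setminus\mathrm{int}\,Z$ is the union of one part for each zone, one for each widened band, and bundles of pairs of pants. The bases of these bundles are the free regions of complexity zero, closed up and trimmed along the widened bands. They are surfaces with corners whose sides lie on bands or on zones. By Theorem \ref{cutting} and Lemma \ref{euler}, they satisfy (\ref{count}).

\subsection{Proof of Theorem \ref{main}}

Call a metric on a part of $M$ \textit{adapted} if it is a product near $\partial Z$ and is invariant on $\partial Z$.

Given a hyperbolic surface with geodesic boundary circles of length one, remove the $\epsilon$-collar of its boundary. On the next collar $\epsilon\leq u\leq2\epsilon$, replace $du^2+\cosh^2(u)\,d\theta^2$ by $du^2+w(u)^2d\theta^2$. Here $w$ is a fixed positive function equal to $1$ near $\epsilon$ and to $\cosh u$ near $2\epsilon$. We call the result the \textit{trimmed metric} $\mathbf m$. It is preserved by hyperbolic isometries, and its curvature and area are $O(1)$.

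We now give each part of $M$ an adapted metric.

\subsubsection{Pairs of pants}

All fibers are isometric and have finite isometry group, so the bundle has a canonical flat connection. Near the boundary of its base we have the metric $dt^2+ds^2$. The side lengths lie in a finite set: sides on bands have length one, and the others are determined by the pants words. Extend this base metric by Lemma \ref{base}, and take its local product with $\mathbf m$. By (\ref{count}), these parts have total volume $O(N)$.

\subsubsection{Bands}

The family $y(t)$ with its tubes removed is a compact $3$-manifold with corners, the \textit{block} of $Y$. Fix a $G_Y$-invariant adapted metric on it which is $dt^2+\mathbf m$ on the pairs of pants near $t=\pm2$. The part of $M$ over a widened band is identified, by fiberwise hyperbolic isometries, with the product of the block and $[0,1]$. Give it the product metric. The identification is unique up to $G_Y$, so the metric does not depend on it.

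\subsubsection{Disc zones}

Over $\partial D$, the part of $M$ in the zone is a union of blocks and of families of pairs of pants. These already have metrics, which depend only on the model of the zone. Take their product with $ds^2$ near $\partial D$, and extend it to an adapted metric on the whole part. There are finitely many models, including the initial zones, and we make this choice once for each.

\subsubsection{Annular zones}

Treat the two collars in the same way, choosing their metrics to be locally $\mathbf m+dt^2+ds^2$ at the inner ends, with the $t$-circle of length one.

Over the middle of the zone, we have a path of hyperbolic surfaces with an isometric action of the finite cyclic group generated by $\phi$. Trivialize this family equivariantly, and isometrically on the boundary collars. The middle becomes the product of an interval with the mapping torus of one periodic diffeomorphism. It carries a path $\mathbf m_\tau$ of invariant trimmed metrics, constant near the boundary of the fiber. Use the metric
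\[
\mathbf m_{\tau(s)}+f(s)^2dt^2+ds^2
\]
on a long interval of values of $s$. First let $f$ decrease as $f_\eta$ while $\tau$ is constant. Then keep $f=\eta$ while $\tau$ traverses the path, slowly enough that its derivatives contribute at most one to the curvature. Finally let $f$ return to $1$ by the reverse of $f_\eta$. The curvature is $O(1)$ independently of $\eta$. For small $\eta$ we have $\int f\,ds\leq5$, so the volume is $O(1)$, however long the path.

\subsubsection{Tubes}

The metrics just defined are products in the normal coordinates near their common faces, and they agree there. They give a smooth adapted metric on $M$ with curvature $O(1)$ and volume $O(N)$.

The induced invariant metric $\theta^2+\mathbf k$ on $\partial Z$ also has volume $O(N)$. The curvature of $\mathbf k$, $d\theta$ and $\nabla d\theta$ are $O(1)$. Indeed, $\theta$ is flat along the bundles of pants and the middles of annular zones, where $\mathbf k$ is the base metric constructed above, and the other parts come from finitely many models. Lemma \ref{tube} extends the metric over $Z$ with curvature $O(1)$ and volume $O(N)$. This completes the proof. \qed

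\section{Examples}\label{sec:examples}

\subsection{Infinite Families}\label{sec:infinite}

Theorem \ref{main} is not a consequence of finiteness of diffeomorphism types. Let $h\geq2$, send one standard generator of $\pi_1(B)$ to $\psi^k$, and send the others to the identity. If $\psi$ is a nonseparating Dehn twist, the first homology of the total space has torsion subgroup $\Z/k$. If $\psi$ is pseudo-Anosov, the total spaces contain $\pi_1$-injective hyperbolic $3$-manifolds whose volumes tend to infinity. In both families the minimal volume stays bounded.

Over the sphere, there are infinitely many total spaces of genus two fibrations with the same number of critical points \cite{OS00}. There are also infinite families of pairwise nondiffeomorphic, simply connected total spaces with fixed $g$ and $n$ \cite{FS04}. Theorem \ref{main} applies uniformly to each such family.

\subsection{Bases of Other Dimensions}

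Let $M_k$ be the mapping torus of $\psi^k$, with $\psi$ pseudo-Anosov. Its simplicial volume is $k$ times a positive number. If $H$ is a closed oriented hyperbolic manifold of dimension $m-1\geq2$, then $M_k\times H$ is an $F$-bundle over the fixed $m$-manifold $S^1\times H$. Its simplicial volume is at least the product of those of its factors. By Gromov's inequality \cite{Gro82}, the minimal volumes of $M_k$ and of $M_k\times H$ tend to infinity.

Thus two is the only positive dimension in which the $F$-bundles over every fixed closed oriented base have bounded minimal volume.

\section{Applications}\label{sec:apps}

\subsection{Finiteness up to Collapsed Parts}

\begin{theorem}\label{finite}
Fix $g\geq2$ and an integer $\chi$. There is a finite list of compact $4$-manifolds with corners such that every genus $g$ Lefschetz fibration with Euler characteristic $\chi$ is a union
\[
X=X_0\cup Z\cup(S\times[0,1])
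\]
of submanifolds with disjoint interiors. Here $X_0$ is diffeomorphic to a member of the list, $Z$ is a circle bundle over a compact $3$-manifold, and $S$ is a compact Seifert fibered $3$-manifold. These manifolds may be disconnected, and $S$ may be empty.
\end{theorem}

\begin{proof}
Let $Z$ be the tubes, and let $S\times[0,1]$ be the middles of the annular zones. The rest is assembled from $O(N)$ standard parts and from flat bundles of pants over surfaces satisfying (\ref{count}). These bundles have finite structure group, and the gluing maps are fiberwise hyperbolic isometries. Since $N\leq|\chi|+4g$, there are finitely many possibilities for the parts and, up to isotopy, for the gluing maps.
\end{proof}

\subsection{Entropy and Homology Growth}

Let $\mathrm{ent}(X)$ be the infimum of the topological entropies of the geodesic flows of metrics of volume one on $X$.

\begin{corollary}
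Let $X$ be a Lefschetz fibration of genus $g\geq2$. Then
\[
\mathrm{ent}(X)^4+\inf_{\mathbf g}\int_X|\mathrm{Rm}_{\mathbf g}|^2\,d\vol_{\mathbf g}=O(|\chi(X)|+1).
\]
If $X$ is a surface bundle with $h\geq2$, and $X_i\to X$ is a tower of finite regular covers whose fundamental groups have trivial intersection, then for all $j$
\[
\limsup_{i\to\infty}\frac{\log|\mathrm{tors}\,H_j(X_i;\Z)|}{\deg(X_i\to X)}=O(\chi(X)).
\]
\end{corollary}

\begin{proof}
The curvature integral is bounded using the metric of Theorem \ref{main}, and $\mathrm{ent}(X)^4\leq3^4\MinVol(X)$; see \cite{PP03}. For a closed oriented aspherical manifold, Sauer bounds the displayed limit by a constant times the volume \cite{Sau16}. His constant depends only on the dimension and on an upper bound for the volumes of unit balls in the universal cover. The condition $|\sec|\leq1$ provides such a bound.
\end{proof}

\subsection{Dependence on the Genus}

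Our constant is multiplied at each of the $3g-3$ steps of the cutting algorithm, and the proof gives no useful control of its growth. Products of surfaces suggest the following stronger statement, which we leave open.

\begin{conjecture}\label{conj}
There is an absolute constant $C$ such that every Lefschetz fibration satisfies $\MinVol(X)\leq C\,(g(h+1)+n)$.
\end{conjecture}

\appendix
\section{Tightening and Short Loops}\label{sec:loops}

We prove Lemma \ref{short} by induction on $k$, using the tightening procedure of \cite{MM00} in the manner of \cite{Web15,Web20}.

\subsection{Setup}

A \textit{loop} is a cyclic sequence of curves in which neighbors are equal or adjacent. After deleting repetitions, it defines a word with trivial monodromy. There are finitely many orbits of loops of length at most three, so we may assume $k\geq4$.

A loop has a \textit{shortcut} if two of its terms are closer in $\cC(W)$ than along the loop. In that case it splits into two shorter loops, and induction applies. Every loop of length at least four in the Farey graph has a repeated vertex or a chord. We may therefore assume $\xi(W)\geq2$.

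We work with cyclic sequences $(m_i)_{i\in\Z/k}$ of nonempty multicurves such that each $m_i\cup m_{i+1}$ is a multicurve. A \textit{thread} is a loop obtained by choosing one curve from each $m_i$. Initially the $m_i$ are the curves of the given loop.

For a finite set $S$ of curves, let $E(S)$ be the subsurface that it fills. This is a regular neighborhood of the geodesic representatives, together with the complementary discs and peripheral annuli. Any curve or essential subsurface which can be isotoped off each member of $S$ can be isotoped off $E(S)$.

To \textit{tighten at $i$} is to replace $m_i$ by the non-peripheral boundary curves of $E(m_{i-1}\cup m_{i+1})$. The old $m_i$ can be isotoped off this subsurface. So the new multicurve is nonempty, and it has zero intersection with the old $m_i$ and with $m_{i\pm1}$.

\subsection{The Tightening Lemma}

A multicurve \textit{cuts} a connected essential subsurface $Y$, possibly an annulus, if it cannot be isotoped off $Y$.

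\begin{lemma}\label{tight}
After tightening at $1,\dots,k$ in turn, the following holds for every $i$: each $Y$ cut by $m_i$ is cut by $m_{i-1}$ or by $m_{i+1}$.
\end{lemma}

\begin{proof}
The property holds at $i$ immediately after tightening there. We check that it survives tightening at $i+1$; the case of $i-1$ is symmetric.

Let $E=E(m_i\cup m_{i+2})$, and suppose that $Y$ is cut by $m_i$ but not by the new $m_{i+1}$. Then $Y$ can be isotoped into $E$ or into its complement. It lies in $E$, because $m_i\subset E$ cuts it. The old $m_{i+1}$ can be isotoped off $E$, so it did not cut $Y$. Hence $m_{i-1}$ cuts $Y$.
\end{proof}

\subsection{Proof of Lemma \ref{short}}

Suppose that we replace one term of a loop by a curve having zero intersection with it and with both of its neighbors. The two loops differ by two loops of length at most three. Every thread of the tightened sequence is reached from the given loop by at most $2k$ such replacements, so it suffices to fill one thread. If some thread has a shortcut, induction applies. Suppose that none does.

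Let $Y$ be a proper connected essential subsurface, and let $I$ be the set of indices $i$ for which $m_i$ does not cut $Y$. For $i,j\in I$, the curves of $m_i$ and $m_j$ are within distance two in $\cC(W)$, by way of a boundary curve of $Y$. So $i$ and $j$ are at cyclic distance at most two.

By Lemma \ref{tight}, every maximal interval in the complement of $I$ has at least two elements. If there were two such intervals, the elements of $I$ bounding one of them would be at distance at least three in both directions around the cycle. This is impossible. Hence the indices for which $m_i$ cuts $Y$ are consecutive.

By (C3), any two curves of a thread which project to $Y$ have projections at distance at most $3k$. Their distance in $\cC(W)$ is at most $k$. A second application of (C3) bounds their intersection number in terms of $k$ and $W$. There are finitely many $\Mod(W)$-orbits of $k$-tuples of curves with bounded pairwise intersections. Add the corresponding words to $\cL$; the thread is then filled by a single cell. \qed

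\end{document}
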